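\documentclass{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\cd{\operatorname{cd}}
\def\vcd{\operatorname{vcd}}
\def\cat{\operatorname{cat}}
\def\gd{\operatorname{\underline{gd}}}
\def\sing{\mathrm{sing}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[The proper dimension of the product]
{The proper dimension of the product of virtually Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the minimal dimension of a classifying space for proper actions can exceed the virtual cohomological dimension by a factor arbitrarily close to $2$. The largest factor previously known to us is $3/2$. The examples are products, taken over distinct primes $p$, of extensions of right-angled Coxeter groups by finite $p$-groups.

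For every $m\ge 2$ we also construct a torsion-free hyperbolic group with $\cd_{\Z}=2m-1$ and $\cd_{\Q}\le m$. This answers the question whether the ratio $\cd_{\Q}/\cd_{\Z}$ of a hyperbolic group can be less than $2/3$.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a question of K.~Brown on proper actions~\cite{Br1}. A {\em model for $\underline EG$} is a $G$-CW complex with finite stabilizers in which the fixed set of every finite subgroup is contractible. The least dimension of a model is the {\em proper dimension} $\gd G$. A virtually torsion-free group satisfies $\vcd G\le\gd G$, and Brown asked whether equality holds. Leary and Nucinkis~\cite{LN} showed that it does not. The largest ratio that we know of in the literature is given by the following
\begin{thm}[Leary--Petrosyan~\cite{LP}]
For every $n\ge 1$ there is a virtually torsion-free group $G$ with a cocompact model for $\underline EG$ such that $\vcd G=2n$ and $\gd G=3n$.
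\end{thm}

This leaves a quantitative form of Brown's question.
\begin{question}\label{brown}
Does every virtually torsion-free group $G$ satisfy $$\gd G\le\tfrac32\vcd G\ ?$$
\end{question}

We prove that the answer is negative, and that it stays negative if $3/2$ is replaced by any constant less than $2$.
\begin{thm}\label{main}
For all $m\ge 2$ and $s\ge 1$ there is a semidirect product $G$ of a right-angled Coxeter group and a finite nilpotent group such that $G$ has a cocompact model for $\underline EG$ and
$$\vcd G=(s+1)m-1,\qquad \gd G=s(2m-1).$$
\end{thm}
For example, $m=4$ and $s=5$ give $\vcd G=23$ and $\gd G=35$.

The idea comes from Dranishnikov's work on lens spaces~\cite{Dr2}. The space $L^n_p$ has Lusternik--Schnirelmann category $n$, but $\cat(L^n_p\times L^n_q)=n+1$ for distinct primes $p,q>n/2$. Behind this is the fact that the obstructions carried by the two factors have coprime orders, so that their products vanish. We apply this cancellation to $\vcd$. The obstruction that detects $\gd$ has infinite order, and therefore it survives in the product. The role of $L^n_p$ is played by a group almost half of whose dimension is visible only at the prime $p$.
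\begin{thm}\label{prime}
For every prime $p$ and every $m\ge 2$ there are a right-angled Coxeter group $W$ and a finite $p$-group $P$ acting on it such that

(1) the commutator subgroup $\Gamma\subset W$ has $\cd_k\Gamma=m$ for every field $k$ of characteristic different from $p$;

(2) $\cd_{\F_p}\Gamma=\cd_{\Z}\Gamma=2m-1$;

(3) the group $G=W\rtimes P$ has a cocompact $(2m-1)$-dimensional model $X$ for $\underline EG$ with $H_{2m-1}(X,X^{\sing};\Q)\ne 0$.
\end{thm}
Here $X^{\sing}$ is the set of points with nontrivial stabilizer. The use of this set, and of finite extensions of Coxeter groups, follows~\cite{LP}. For $m=2$, groups with properties (1) and (2) go back to Bestvina and Mess~\cite{BM} and to Dranishnikov~\cite{Dr1}, who observed that the product of two of them with different primes has dimension $5$ (see also~\cite{DL}). These examples led to the following question, which is recorded in Kapovich's list~\cite{Ka}.
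\begin{question}\label{ratio}
Is there a torsion-free hyperbolic group with $\cd_{\Q}/\cd_{\Z}<2/3$?
\end{question}

In the last section we answer it by combining our construction with theorems of Januszkiewicz and \'Swi\k{a}tkowski.
\begin{thm}\label{hyp}
For every prime $p$ and every $m\ge 2$ there is a torsion-free hyperbolic group $H$ with $\cd_{\Z}H=\cd_{\F_p}H=2m-1$ and $\cd_kH\le m$ for every field $k$ of characteristic different from $p$.
\end{thm}

Most of the paper is occupied by the construction of the nerve of $W$. We alternate two operations: multiplication by a circle and passage to a poset of cosets. Together they raise the dimension by two, while away from $p$ they raise the homological dimension only by one. Iterating coset constructions to get Coxeter groups of large dimension is known from the work of Osajda~\cite{O} and of Constantinescu, Kahle, and Varbaro~\cite{CKV}. The new point is that we take cosets in the dual of a space of polynomials over $\F_p$. Then the Chevalley--Warning theorem kills the top homology away from $p$.

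\section{Preliminaries}

\subsection{Dimensions of groups}
By $\cd_R\Gamma$ we denote the projective dimension of $R$ as an $R\Gamma$-module. It does not increase on passing to a subgroup, and $\cd_k(\Gamma\times\Gamma')\le\cd_k\Gamma+\cd_k\Gamma'$. The next two facts are well known.

\begin{prop}\label{fields}
If $\Gamma$ has a finite $K(\Gamma,1)$, then $\cd_{\Z}\Gamma$ is the maximum of $\cd_k\Gamma$ over the prime fields $k$.
\end{prop}
\begin{proof}
Let $n=\cd_{\Z}\Gamma$. Then $M=H^n(\Gamma;\Z\Gamma)$ is a nonzero finitely generated $\Z\Gamma$-module and $H^n(\Gamma;k\Gamma)=M\otimes k$ (see~\cite[VIII.6]{Br2}). On a simple quotient of $M$ every prime acts as zero or bijectively. So this quotient is a vector space over a prime field $k$, and $M\otimes k\ne0$. The opposite inequality is clear.
\end{proof}

\begin{prop}\label{sing}
If $X$ is a model for $\underline EG$ and $H_n(X,X^{\sing};\Q)\ne0$, then $\gd G\ge n$.
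\end{prop}
\begin{proof}
Any two models are $G$-homotopy equivalent, and $G$-maps preserve singular sets. Hence the homotopy type of the pair $(X,X^{\sing})$ does not depend on the model.
\end{proof}

\subsection{Holes in posets}
We identify a poset with its order complex and put $\Lambda_{>a}=\{b\in\Lambda\mid b>a\}$. In this subsection posets are finite and homology is taken over a fixed field $k$. As usual, $\tilde H_{-1}(\emptyset)=k$.

We call $\Lambda$ {\em locally $n$-dimensional} if $\tilde H_i(\Lambda_{>a})=0$ for all $a\in\Lambda$ and $i\ge n$. A {\em hole} in $\Lambda$ is a downward closed subset $A$. We write
$$h_i(A)=H_i(\Lambda,\Lambda\setminus A)$$
and call $A$ {\em $n$-null} if $h_n(A)=0$.

\begin{lem}\label{holes}
Let $\Lambda$ be locally $n$-dimensional. Then

(1) $h_i(A)=0$ for every hole $A$ and all $i>n$;

(2) a union of $n$-null holes is $n$-null;

(3) $H^i(\Lambda;M)=0$ for $i>n$ and every local system $M$ of $k$-vector spaces.
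\end{lem}
\begin{proof}
Add the elements of $A$ to $\Lambda\setminus A$ one at a time, larger elements first. Adding $a$ attaches a cone over $\Lambda_{>a}$, so the relative homology of this step is $\tilde H_{i-1}(\Lambda_{>a})$. This gives (1). The same argument with $A=\Lambda$ gives (3), since a local system on a cone is constant. Finally, (2) follows from (1) and the Mayer--Vietoris sequence
$$h_{n+1}(A\cap B)\to h_n(A\cup B)\to h_n(A)\oplus h_n(B).\qedhere$$
\end{proof}

Let $C$ be the poset of vertices and edges of a cycle of length at least $4$. For $\tau\in C$ let $\bar\tau=\{\tau'\mid\tau'\le\tau\}$. The {\em slices} of a hole $A\subset\Lambda\times C$ are the holes $A_\tau=\{a\mid(a,\tau)\in A\}$ in $\Lambda$.

\begin{lem}\label{circle}
Let $\Lambda$ be locally $n$-dimensional, $n\ge1$, with $H_n(\Lambda)=0$. Then

(1) $\Lambda\times C$ is locally $(n+1)$-dimensional and $H_i(\Lambda\times C)=0$ for $i\ge n+1$;

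(2) if all slices of a hole $A\subset\Lambda\times C$ are $n$-null and $A_t=\Lambda$ for some vertex $t$, then $H_n((\Lambda\times C)\setminus A)=0$.
\end{lem}
\begin{proof}
(1) The poset $(\Lambda\times C)_{>(a,\tau)}$ is homeomorphic to the join $\Lambda_{>a}\ast C_{>\tau}$ (see~\cite[\S1]{Q}), and $C_{>\tau}$ is empty or $S^0$. This proves the first claim. The second follows from the K\"unneth formula, since $H_i(\Lambda)=0$ for $i\ge n$ by Lemma~\ref{holes}(1).

(2) Since $C\setminus\bar\tau$ is an arc, the homology of $(C,C\setminus\bar\tau)$ is $k$ in degree one. By the K\"unneth formula, $h_{n+1}(A_\tau\times\bar\tau)=h_n(A_\tau)=0$. The holes $A_\tau\times\bar\tau$ have union $A$, so $h_{n+1}(A)=0$ by Lemma~\ref{holes}(2). Therefore $H_n((\Lambda\times C)\setminus A)$ injects into $H_n(\Lambda\times C)$. This injection factors through $H_n(\Lambda\times(C\setminus\{t\}))=H_n(\Lambda)=0$.
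\end{proof}

\subsection{Posets of cosets}
Let $\Lambda$ be a finite family of nontrivial finite subgroups of a group $\Omega$, ordered by inclusion. By $D(\Omega,\Lambda)$ we denote the poset of all cosets $a\ell$, where $a\in\Omega$ and $\ell\in\Lambda\cup\{1\}$. The cosets of the trivial subgroup are called {\em points}. The poset of elements above a point is $\Lambda$, and the poset of elements above $a\ell$ is $\Lambda_{>\ell}$. In particular, $\dim D(\Omega,\Lambda)=\dim\Lambda+1$.

\begin{lem}\label{top}
Let $\dim\Lambda=n\ge1$ and $D=D(\Omega,\Lambda)$.

(1) Suppose that a group $P$ acts on $\Omega$ by automorphisms preserving $\Lambda$, and that $H_n(\Lambda,\Lambda^{\sing};\Q)\ne0$. Then $H_{n+1}(D,D^{\sing};\Q)\ne0$ for the action of $\Omega\rtimes P$.

(2) Suppose that $\Omega$ is finite, $H_n(\Lambda;k)\ne0$, and some nonzero function $\theta:\Omega\to k$ has zero sum over every coset $a\ell$ with $\ell\in\Lambda$. Then $H_{n+1}(D;k)\ne0$.
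\end{lem}
\begin{proof}
For an $n$-chain $z$ in $\Lambda$ let $z_a$ be the cone with apex $a$ over the copy of $z$ in $D_{>a}$. There are no simplices of dimension $n+2$, so it suffices to find nonzero cycles.

(1) A simplex of $D$ that contains no point is fixed by a conjugate of some $\ell\in\Lambda$, so it is singular. The stabilizer of the point $1$ is $P$. Hence for a nonzero relative cycle $z$ the chain $z_1$ is a nonzero relative cycle.

(2) For a nonzero cycle $z$ consider $\sum_a\theta(a)z_a$. In its boundary the coefficient of a simplex $a\ell_0<\dots<a\ell_n$ is a multiple of the sum of $\theta$ over $a\ell_0$. So the boundary is zero.
\end{proof}

Now let $\Omega$ be a finite vector space over $\F_p$. For a hole $U\subset\Lambda$ let $\la U\ra$ be the sum of its members. For $w\in\Omega$ we define a hole in $D(\Omega,\Lambda)$ by
$$B(w,U)=\{w'+\ell\mid w'\in w+\la U\ra,\ \ell\in U\cup\{0\}\}.$$
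For a linear function $\psi:\la U\ra\to\F_p$ let $U_\psi=\{\ell\in U\mid\psi(\ell)=0\}$. The following is a version of the formula for the homology of real toric spaces (see~\cite{CP}).

\begin{lem}\label{characters}
Over an algebraically closed field $k$ of characteristic different from $p$,
$$h_i(B(w,U))\cong\bigoplus_\psi\tilde H_{i-1}(\Lambda\setminus U_\psi).$$
\end{lem}
\begin{proof}
The relative chain complex is spanned by the simplices whose least element lies in $B(w,U)$. Such a simplex is determined by a chain $\ell_0<\dots<\ell_i$ in $\Lambda\cup\{0\}$ with $\ell_0\in U\cup\{0\}$ and a coset of $\ell_0$ in $w+\la U\ra$. Thus the complex is a sum of permutation modules $k[\la U\ra/\ell_0]$ indexed by these chains.

Since $p$ is invertible in $k$, the complex splits according to the characters of $\la U\ra$, which we identify with the functions $\psi$. The $\psi$-part of $k[\la U\ra/\ell_0]$ is one-dimensional if $\psi(\ell_0)=0$ and is zero otherwise. As its generator we take the image of the idempotent of $\psi$. These generators are compatible with the face maps. So the $\psi$-part of the complex is the chain complex of the pair $(\Lambda\cup\{0\},\Lambda\setminus U_\psi)$, and $\Lambda\cup\{0\}$ is a cone.
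\end{proof}

\subsection{The Chevalley--Warning theorem}
We use the following form of it~\cite[Theorem 6.11]{LiN}.
\begin{thm}[Warning]
If a system of polynomial equations on $\F_p^N$ whose degrees have sum at most $\delta$ has a solution, then it has at least $p^{N-\delta}$ solutions.
\end{thm}

\begin{cor}\label{CW}
Let $Y$ be a finite vector space over $\F_p$. Consider a system of polynomial equations on $Y^n$ which is satisfied by $0$ and whose degrees have sum at most $\delta$. If $\dim Y>\delta+n$, then the system is satisfied by a linearly independent $n$-tuple.
\end{cor}
\begin{proof}
There are at most $p^{n+(n-1)\dim Y}<p^{n\dim Y-\delta}$ dependent $n$-tuples.
\end{proof}

\section{A tower of flag complexes}

Fix a prime $p$ and $m\ge2$. Put $J=m-1$ and
$$b_0=1,\qquad b_{j+1}=p^{2b_j},\qquad d_j=6b_j.$$
The construction depends on integers $r_0,\dots,r_{J-1}\ge3$, which will be chosen in Section~\ref{homology}. For $0\le j\le J$ we define a finite vector space $\Omega_j$ over $\F_p$, a poset $\K_j$ of affine subspaces of $\Omega_j$ with at most $b_j$ points each, and a finite $p$-group $P_j$ of affine transformations preserving $\K_j$.

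Let $\Omega_0=0$, $\K_0=\{\Omega_0\}$, and $P_0=1$. Suppose that level $j<J$ is defined. Arrange the nonzero vectors of $R_j=\F_p^{r_j}$ in a cycle in any order. Let $C_j$ be the poset of vertices and edges of this cycle, viewed as subsets of $R_j$. Put
$$\L_j=\K_j\times C_j$$
and regard $(c,\tau)\in\L_j$ as the subset $c\times\tau\subset\Omega_j\times R_j$. The members of $\K_j$ and $\L_j$ will be called {\em cells}.

Let $\Omega_{j+1}$ be the dual of the space of polynomial functions $\Omega_j\times R_j\to\F_p$ of degree at most $d_j$ that vanish on $\Omega_j\times0$. Evaluation defines a polynomial map
$$e:\Omega_j\times R_j\to\Omega_{j+1}$$
of degree at most $d_j$ with $e(x,0)=0$. Its image spans $\Omega_{j+1}$. For $S\subset\Omega_j\times R_j$ we denote the span of $e(S)$ by $\la S\ra$.

\begin{lem}\label{indep}
The map $e$ takes any set of at most $d_j$ points of $\Omega_j\times(R_j\setminus0)$ injectively to a linearly independent set. This applies to the union of any three cells of $\L_j$.
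\end{lem}
\begin{proof}
Let $u=(x,t)$ be one of the points. For each of the other points take an affine function that vanishes there but not at $u$. Multiply these functions and a linear function on $R_j$ that does not vanish at $t$. The product has degree at most $d_j$ and vanishes on $\Omega_j\times 0$. Among our points it is nonzero only at $u$.
\end{proof}

Thus $\ell\mapsto\la\ell\ra$ identifies $\L_j$ with a poset of nonzero subspaces of $\Omega_{j+1}$, and $\la\ell\ra\cap\la\ell'\ra=\la\ell\cap\ell'\ra$. The group $P_j$ acts on $\Omega_j\times R_j$ through the first factor. Hence it acts linearly on $\Omega_{j+1}$, and $e$ is equivariant. We define
$$\K_{j+1}=D(\Omega_{j+1},\L_j),\qquad P_{j+1}=\Omega_{j+1}\rtimes P_j.$$
A cell of $\K_{j+1}$ has at most $p^{2b_j}=b_{j+1}$ points. By induction, every point of $\Omega_j$ is a cell of $\K_j$, and a nonempty intersection of cells is a cell.

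\begin{prop}\label{classes}
We have $\dim\K_j=2j$, $H_{2j}(\K_j;\F_p)\ne0$, and $H_{2j}(\K_j,\K_j^{\sing};\Q)\ne0$ for the action of $P_j$.
\end{prop}
\begin{proof}
This is clear for $j=0$. Multiplication by the circle $C_j$ raises the dimension and the degrees of both classes by one. Then we apply Lemma~\ref{top}, with $\theta=1\in\F_p$ in part (2).
\end{proof}

Let $K_j$ and $L_j$ be the simplicial complexes whose simplices are the nonempty subsets of the cells of $\K_j$ and $\L_j$ respectively.

\begin{prop}\label{flag}
The complexes $K_j$ are flag.
\end{prop}
\begin{proof}
Assume that $K_j$ is flag. Then so is $L_j$, since the cycle has length at least $4$. Let $S$ be a set of pairwise adjacent vertices of $K_{j+1}$. After a translation we may assume that $0\in S$. Then every $a\in S$ can be written as $\sum_u\hat a(u)e(u)$, where the function $\hat a$ is supported in a cell of $\L_j$. For $a,b\in S$ the vector $a-b$ also has such an expansion. By Lemma~\ref{indep} this expansion is $\hat a-\hat b$, so $\hat a-\hat b$ is supported in a cell.

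Suppose that $\hat a(u)\ne0$ and $\hat b(v)\ne0$. Then one of $\hat a$, $\hat b$, $\hat a-\hat b$ is nonzero at both $u$ and $v$. Hence $u$ and $v$ lie in a common cell. Since $L_j$ is flag, all the supports lie in one cell $\ell$, and $S\subset\la\ell\ra$.
\end{proof}

Let $\Theta_j$, $j\ge1$, be the join of the cycle $L_0$ with $j-1$ copies of $S^0$.

\begin{prop}\label{sphere}
For $j\ge1$ the complex $K_j$ contains a cone over $\Theta_j$ as a full subcomplex.
\end{prop}
\begin{proof}
By Lemma~\ref{indep}, two vertices $e(u)$ and $e(v)$ are adjacent in $K_{j+1}$ if and only if $u$ and $v$ are adjacent in $L_j$. So $0$ and the vertices $e(u)$ span a cone over $L_j$. This settles the case of $K_1$. Suppose that $K_j$ contains a full cone over $\Theta_j$ with apex $x$. Take consecutive vertices $t',t,t''$ of $C_j$. Then $\Theta_j\times\{t\}$, $(x,t')$, and $(x,t'')$ span a full copy of $\Theta_{j+1}$ in $L_j$.
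\end{proof}

\section{On the homology of the tower away from $p$}\label{homology}

By Lemma~\ref{characters}, the homology of $\K_{j+1}$ is governed by the zero sets of polynomials in $\L_j$. We are going to cover the slices of these zero sets by standard null holes, which we call blocks.

\subsection{Tests}
An {\em $E$-test} on a vector space $\Omega$ is a polynomial map $g:\Omega^E\to\F_p^E$ of degree at most $E$. A nonempty set $S\subset\Omega$ {\em passes} $g$ if $g$ vanishes on $S^E$. By adding dummy variables and zero coordinates, we can regard an $E$-test as an $E'$-test for any $E'\ge E$.

\begin{lem}\label{near}
There is a number $E'=E'(p,j,E)$, independent of $r_0,\dots,r_{J-1}$, with the following property. For every $E$-test $g$ on $\Omega_{j+1}$, every $w\in\Omega_{j+1}$, and every $\tau\in C_j$ there is an $E'$-test on $\Omega_j$ which $S$ passes if and only if $w+\la S\times\tau\ra$ passes $g$.
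\end{lem}
\begin{proof}
Write the $i$-th argument of $g$ as $w+\sum_{u\in S\times\tau}\alpha_{iu}e(u)$. Then $g$ becomes a polynomial map of degree at most $E$ in the $\alpha_{iu}$. Reduce it so that all exponents are less than $p$. It vanishes identically if and only if all its coefficients vanish, and each monomial involves at most $E$ of the points $u$. Therefore $w+\la S\times\tau\ra$ passes $g$ if and only if
$$g\Big(w+\sum_{l=1}^E\alpha_{1l}e(x_l,t_l),\ \dots,\ w+\sum_{l=1}^E\alpha_{El}e(x_l,t_l)\Big)=0$$
for all $x_l\in S$, $t_l\in\tau$, and $\alpha_{il}\in\F_p$. These are at most $E2^Ep^{E^2}$ equations of degree at most $Ed_j$ in $x_1,\dots,x_E$.
\end{proof}

\begin{lem}\label{far}
There is a number $N=N(p,j,E,n,|\Omega_j|)$, independent of $r_j$, with the following property. Let $S\subset\Omega_j$ be possibly empty, let $\tau\in C_j$, and suppose that $w+\la S\times\tau\ra$ passes an $E$-test $g$ on $\Omega_{j+1}$. Then every subspace $Y\subset R_j$ with $\dim Y\ge N$ contains an $n$-dimensional subspace $Y'$ such that
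$$w+\la S\times\tau\ra+\la\Omega_j\times Y'\ra$$
passes $g$.
\end{lem}
\begin{proof}
Let $Y'$ be the span of $y=(y_1,\dots,y_n)\in Y^n$. The elements of the displayed set are
$$w+\nu+\sum_{x\in\Omega_j,\ \beta\in\F_p^n}\gamma_{x\beta}\,e(x,\beta_1y_1+\dots+\beta_ny_n),$$
where $\gamma_{x\beta}\in\F_p$ and $\nu$ is one of at most $p^{2|\Omega_j|}$ vectors of $\la S\times\tau\ra$. So passing $g$ is a system of equations in $y$ of degree at most $Ed_j$. The number of equations is bounded in terms of $p$, $E$, $n$, and $|\Omega_j|$. Since $e(x,0)=0$, the system is satisfied by $y=0$. We apply Corollary~\ref{CW}.
\end{proof}

Now we fix the parameters. First we go down the tower and put
$$E_J=1,\qquad E_j=\max\{d_j,\ E'(p,j,E_{j+1})\}.$$
Then we go up. When $\Omega_j$ is known, we choose $n_j(0)<n_j(1)<\dots<n_j(J)$ with
$$n_j(0)=d_j|\Omega_j|+2,\qquad n_j(h+1)\ge N(p,j,E_{j+1},n_j(h),|\Omega_j|),$$
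and put $r_j=n_j(J)$. This defines $\Omega_{j+1}$.

\subsection{Blocks}
Let $0\le h\le J$. The only {\em block of order $h$} in $\K_0$ is $\K_0$ itself. A {\em block of order $h$} in $\K_{j+1}$ is a hole $B(w,U)$, where the hole $U\subset\L_j$ satisfies two conditions:

(a) every nonempty slice $U_\tau$ is a block of order $h$ in $\K_j$;

(b) there is a subspace $Y\subset R_j$ with $\dim Y\ge n_j(h)$ such that $U_t=\K_j$ for all $t\in Y\setminus0$.

By induction, a block of order $h+1$ is a block of order $h$, and $\K_j$ is a block of order $J$ in itself. We denote the union of the cells of a block $B$ by $|B|$. Thus $|B(w,U)|=w+\la U\ra$, and $B(w,U)$ does not change if $w$ is replaced by another point of this set.

\begin{lem}\label{ramsey}
Let $B\subset\K_j$ be a block of order $h+1$, and suppose that a cell $c\in B$ passes an $E_j$-test $g$. Then there is a block $B'$ of order $h$ such that $c\in B'\subset B$ and $|B'|$ passes $g$.
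\end{lem}
\begin{proof}
For $j=0$ there is nothing to prove. Assume the lemma for $j$, and let $c\in B=B(w,U)\subset\K_{j+1}$. We may assume that $w\in c$.

Suppose first that $c=w+\la c_0\times\tau\ra$ with $(c_0,\tau)\in U$. Then $c_0$ belongs to the block $U_\tau$ and passes the $E_j$-test of Lemma~\ref{near}. By the induction assumption there is a block $B_0$ of order $h$ such that $c_0\in B_0\subset U_\tau$ and $w+\la|B_0|\times\tau\ra$ passes $g$. If $c=\{w\}$, we take $B_0=\emptyset$ and any $\tau$, and the last property still holds.

Let $Y$ be the subspace from condition (b) for $U$. By Lemma~\ref{far} it contains a subspace $Y'$ of dimension $n_j(h)$ such that
$$w+\la|B_0|\times\tau\ra+\la\Omega_j\times Y'\ra$$
passes $g$. This set equals $w+\la U'\ra$ for the hole
$$U'=(B_0\times\bar\tau)\ \cup\bigcup_{t\in Y'\setminus0}\K_j\times\{t\}\ \subset\ U.$$
Every nonempty slice of $U'$ is $B_0$ or $\K_j$. So $B'=B(w,U')$ is a block of order $h$, and $c\in B'\subset B$.
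\end{proof}

\subsection{The main computation}

\begin{thm}\label{null}
Over a field $k$ of characteristic different from $p$, the poset $\K_j$ is locally $(j+1)$-dimensional and every block of order $j$ in $\K_j$ is $(j+1)$-null. In particular, $H_i(\K_j;k)=0$ for $i\ge j+1$.
\end{thm}
\begin{proof}
We may assume that $k$ is algebraically closed. The last claim follows from the first two and Lemma~\ref{holes}(1), since $\K_j$ is a block. The theorem is clear for $j=0$. Assume it for some $j<J$. Then Lemma~\ref{circle} applies to $\Lambda=\K_j$ with $n=j+1$. The posets above the elements of $\K_{j+1}$ are $\L_j$ and $(\L_j)_{>\ell}$. So $\K_{j+1}$ is locally $(j+2)$-dimensional by Lemma~\ref{circle}(1).

Let $B(w,U)\subset\K_{j+1}$ be a block of order $j+1$. By Lemma~\ref{characters} we need to show that
$$H_{j+1}(\L_j\setminus U_\psi)=0$$
for every linear function $\psi$ on $\la U\ra$. Extend $\psi$ to $\Omega_{j+1}$ and put $f=\psi\circ e$. Then $f$ is a polynomial of degree at most $d_j$ vanishing on $\Omega_j\times0$, and
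$$U_\psi=\{(c,\tau)\in U\mid f\text{ vanishes on }c\times\tau\}.$$
We check the two conditions of Lemma~\ref{circle}(2).

Claim 1: {\em Every slice $(U_\psi)_\tau$ is $(j+1)$-null.}

The vanishing of $f$ on $S\times\tau$ is an $E_j$-test for $S$, since $E_j\ge d_j\ge2$. A cell $c$ of the slice lies in the block $U_\tau$ of order $j+1$ and passes this test. By Lemma~\ref{ramsey}, $c$ lies in a block of order $j$ which is contained in the slice. Such blocks are $(j+1)$-null by the induction assumption. So the slice is $(j+1)$-null by Lemma~\ref{holes}(2).

Claim 2: {\em $(U_\psi)_t=\K_j$ for some vertex $t$.}

Let $Y$ be the subspace from condition (b). The equations $f(x,t)=0$, $x\in\Omega_j$, in the unknown $t\in Y$ are satisfied by $t=0$. Their degrees have sum at most $d_j|\Omega_j|$, and $\dim Y\ge d_j|\Omega_j|+2$. By Corollary~\ref{CW} they have a solution $t\ne0$, which proves the claim and the theorem.
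\end{proof}

\section{On the dimension of the product}

Let $\K=\K_J$, $K=K_J$, $P=P_J$, and let $V=\Omega_J$ be the vertex set of $K$. Thus $\dim\K=2m-2$. We recall that the right-angled Coxeter group $W$ of the flag complex $K$ is generated by involutions indexed by $V$, two of which commute when the vertices are adjacent. For a simplex $\sigma$ the subgroup $W_\sigma$ generated by its vertices is $(\Z/2)^\sigma$. We identify $\K$ with the poset of the subgroups $W_c$, $c\in\K$.

\subsection{Proof of Theorem~\ref{prime}}
The Davis complex $\Sigma$ is the poset of the cosets $wW_\sigma$, where $\sigma$ is a simplex of $K$ or is empty. It is a subdivision of a CAT(0) cube complex~\cite{Da}. The group $G=W\rtimes P$ acts on it properly and cocompactly by isometries, so $\Sigma$ is a model for $\underline EG$.

Let $\sigma^+$ be the smallest cell containing $\sigma$, and let $\emptyset^+=\emptyset$. The map $wW_\sigma\mapsto wW_{\sigma^+}$ is equivariant and order preserving, and it enlarges each coset. So it defines an equivariant deformation retraction of $\Sigma$ onto
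$$X=D(W,\K).$$
Hence $X$ is a cocompact model for $\underline EG$ of dimension $2m-1$. Proposition~\ref{classes} and Lemma~\ref{top}(1) give (3).

The commutator subgroup $\Gamma$ is the kernel of the abelianization $W\to(\Z/2)^V$. Since the subgroups $W_c$ inject into $(\Z/2)^V$, the group $\Gamma$ acts freely on $X$. Thus
$$X/\Gamma=D((\Z/2)^V,\K)$$
is a finite $K(\Gamma,1)$ of dimension $2m-1$. Apply Lemma~\ref{top}(2) with $k=\F_p$ and $\theta(a)=(-1)^{\sum_va_v}$. In view of Proposition~\ref{classes} we obtain
\begin{equation}\label{modp}
H_{2m-1}(\Gamma;\F_p)\ne0.
\end{equation}
This proves (2).

Let $k$ have characteristic different from $p$. The posets above the elements of $X/\Gamma$ are $\K$ and $\K_{>c}$. By Theorem~\ref{null}, $X/\Gamma$ is locally $m$-dimensional over $k$. So $\cd_k\Gamma\le m$ by Lemma~\ref{holes}(3). By Proposition~\ref{sphere}, $W$ contains the Coxeter group of $\Theta_{m-1}$, which is the product of a cocompact planar reflection group and $m-2$ infinite dihedral groups. Hence $\Gamma$ contains the fundamental group of a closed orientable aspherical $m$-manifold, and $\cd_k\Gamma\ge m$. \qed

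\subsection{Proof of Theorem~\ref{main}}
Take distinct primes $p_1,\dots,p_s$. Let $G_i$, $\Gamma_i$, and $X_i$ be given by Theorem~\ref{prime} for $p_i$ and $m$. The group $G=G_1\times\dots\times G_s$ is a semidirect product of the required form. The complex $X=X_1\times\dots\times X_s$ is a cocompact model for $\underline EG$ of dimension $s(2m-1)$. A point of $X$ is singular if and only if one of its coordinates is singular. Thus
$$(X,X^{\sing})=\prod_{i=1}^s(X_i,X_i^{\sing}).$$
By the K\"unneth formula, $H_{s(2m-1)}(X,X^{\sing};\Q)\ne0$. So $\gd G=s(2m-1)$ by Proposition~\ref{sing}.

The subgroup $\Gamma=\Gamma_1\times\dots\times\Gamma_s$ has finite index in $G$ and has a finite $K(\Gamma,1)$. Since the primes are distinct, over any field $k$ at most one factor has dimension greater than $m$. Hence
$$\cd_k\Gamma\le(2m-1)+(s-1)m=(s+1)m-1.$$
By Proposition~\ref{fields} the same bound holds for $\cd_{\Z}\Gamma=\vcd G$. Finally, $\Gamma$ contains the product of $\Gamma_1$ with $s-1$ fundamental groups of closed orientable aspherical $m$-manifolds. By (\ref{modp}) this product has nonzero homology over $\F_{p_1}$ in degree $(s+1)m-1$. So the bound is attained. \qed

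\begin{rem}
By the Eilenberg--Ganea theorem the finite complexes $X_i/\Gamma_i$ have LS-category $2m-1$, whereas the product of two of them has category $3m-1$. In this sense they are aspherical counterparts of the lens spaces in~\cite{Dr2}.
\end{rem}

All our examples satisfy $\gd G<2\vcd G$, and we do not know whether this is accidental.
\begin{question}
Is there a virtually torsion-free group with $\gd G>2\vcd G$?
\end{question}

\section{On hyperbolic groups}

The groups of Theorem~\ref{prime} contain $\Z^2$. To obtain hyperbolic groups we keep the complex $K$ and replace reflections by a non-positively curved development, in the spirit of~\cite{JS2}. A simplicial complex is called {\em $\kappa$-large} if it is flag and has no full cycle of length less than $\kappa$. Links in a $\kappa$-large complex are $\kappa$-large, and so is its join with a simplex. We need two results from~\cite{JS1}.

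\begin{thm}[{Januszkiewicz--\'Swi\k{a}tkowski~\cite[Theorem 14.1, Proposition 19.1]{JS1}}]\label{JS}
\

(1) For every finite set of spherical simplices there is $\kappa$ such that every $\kappa$-large piecewise spherical complex with simplices of these shapes is CAT(1).

(2) For every simplex and every $\kappa\ge6$ there is a developable simplex of finite groups with the trivial group on the top face and $\Z/p$ on the faces of codimension one, whose development has $\kappa$-large links.
\end{thm}

Apply (2) to a simplex of dimension $|V|$ and take the link of a vertex in the development. We obtain a finite $\kappa$-large complex $T$ of pure dimension $|V|-1$ in which every simplex of codimension one lies in exactly $p$ top simplices. It comes with a simplicial map $\phi:T\to\Delta$ to the simplex with vertex set $V$, and $\phi$ is bijective on each top simplex.

\subsection{Proof of Theorem~\ref{hyp}}
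Realize $\Delta$ as a compact hyperbolic simplex in the Klein model, with barycentric coordinates $x_v$. For each pair $u,v$ of non-adjacent vertices of $K$ choose $0<\epsilon_{uv}<1/|V|$ so that these numbers together with $1$ are linearly independent over $\Q$. Then the inequalities $x_u+x_v\ge\epsilon_{uv}$ cut out a simple convex polytope $\Pi\subset\Delta$. For $\sigma\subset V$ put
$$\Pi_\sigma=\{x\in\Pi\mid x_v=0\text{ for }v\in\sigma\}.$$
Since $K$ is flag, $\Pi_\sigma$ is empty unless $\sigma$ is a simplex of $K$ or $\sigma=\emptyset$. In the latter cases it contains the barycenter of the face of $\Delta$ spanned by $V\setminus\sigma$.

Choose $\kappa\ge6$ by Theorem~\ref{JS}(1) for the faces of the vertex links of $\Pi$, and then choose $T$. Let $Z$ be a component of $\phi^{-1}(\Pi)$. It is a finite piecewise hyperbolic complex glued from copies of $\Pi$ along the facets $\Pi_{\{v\}}$.

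Let $z$ be a vertex of $Z$, and let $\rho$ be the simplex of $T$ that contains $z$ in its interior. Since $\Pi$ is simple, the link of $z$ in $Z$ is the join of the link of $\rho$ in $T$ with a simplex, possibly empty. The vertices of this simplex correspond to the truncating facets at $\phi(z)$. So the link of $z$ is $\kappa$-large and hence CAT(1). By the link condition~\cite[II.5]{BH}, $Z$ is locally CAT($-1$). Thus $Z$ is aspherical and $H=\pi_1(Z)$ is torsion-free and hyperbolic.

The complex $Z$ is built by attaching copies of the convex sets $\Pi_\sigma$, larger $\sigma$ first, along
$$\partial_\sigma=\bigcup_{v\notin\sigma}\Pi_{\sigma\cup\{v\}}.$$
By the nerve theorem, $\partial_\sigma$ is homotopy equivalent to the link of $\sigma$ in $K$. If $\sigma\ne\sigma^+$, this link is a cone. Otherwise the map $\sigma'\mapsto(\sigma')^+$ shows that it is homotopy equivalent to $\K_{>\sigma}$, or to $\K$ when $\sigma=\emptyset$. For any local system $M$, the relative cohomology of such a step is $\tilde H^{i-1}(\partial_\sigma;M)$ with constant coefficients. It vanishes for $i>2m-1$, since $\dim\K=2m-2$. If $M$ is a system of vector spaces over a field $k$ of characteristic different from $p$, it vanishes for $i>m$ by Theorem~\ref{null}. Hence $\cd_{\Z}H\le2m-1$ and $\cd_kH\le m$.

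By Proposition~\ref{classes} there is a nonzero class in $H_{2m-1}(\Pi,\partial_\emptyset;\F_p)\cong H_{2m-2}(\K;\F_p)$. Represent it by a cellular chain $\zeta$ and add the copies of $\zeta$ over all copies of $\Pi$ in $Z$. A cell lying over $\Pi_{\{v\}}$ belongs to a number of copies of $\Pi$ divisible by $p$, because these copies split into groups of $p$ sharing a copy of $\Pi_{\{v\}}$. So the sum is a cycle mod $p$. Its class is nonzero, since it is nonzero modulo $\phi^{-1}(\partial_\emptyset)$. Therefore $H_{2m-1}(H;\F_p)\ne0$, and $\cd_{\F_p}H=\cd_{\Z}H=2m-1$. \qed

\begin{rem}
For $m=3$ we get $\cd_{\Q}H/\cd_{\Z}H\le3/5$, which answers Problem~\ref{ratio}. By the Bestvina--Mess formula~\cite{BM}, the boundary of $H$ has covering dimension $2m-2$ and rational cohomological dimension at most $m-1$.
\end{rem}

\end{document}
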